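\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{recriterion}{Proposition~\ref{prop:criterion}}
\newtheorem*{recompare}{Lemma~\ref{lem:compare}}
\newtheorem*{rekagome}{Lemma~\ref{lem:kagome}}
\newtheorem*{recubic}{Lemma~\ref{lem:cubic}}

\newcommand{\Kag}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{A Spectral Gap for the AKLT Model on the Kagome Lattice\\ and on All Subcubic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
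\maketitle

\begin{abstract}
The antiferromagnet of Affleck, Kennedy, Lieb and Tasaki (AKLT) is a standard test case for proving that a quantum spin system has a spectral gap. The gap on the chain was established in 1988. The hexagonal lattice was treated only in 2020, with heavy numerical assistance, and the spin-2 models on the kagome and square lattices were left open.

We prove that the AKLT model on the kagome lattice is gapped and has a unique zero-energy state in infinite volume. We also prove that a single positive constant bounds the gap from below on every graph of maximum degree three, and that no such constant exists for maximum degree four. The proofs use no computer calculations.

We reduce the gap to correlation decay in a classical antiferromagnet with spins on the sphere. To establish this decay, we use ratio recursions, as Galanis, Goldberg and Yang did for the antiferromagnetic Potts model on the tree.
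\end{abstract}

\section{Introduction}

The AKLT model \cite{AKLT} is a rotation-invariant quantum antiferromagnet that can be defined on any graph. Let $G=(V,E)$ be a finite graph; when defining the model, we always assume that $G$ is simple and has no isolated vertices. A vertex $v$ of degree $d_v$ carries a spin $d_v/2$, that is, a copy $\mathcal H_v$ of the irreducible unitary representation of $SU(2)$ of dimension $d_v+1$. For an edge $e=uv$, let $P_e$ be the orthogonal projection of $\mathcal H_u\otimes\mathcal H_v$ onto its subspace of largest total spin. The \emph{Hamiltonian} of the model is the operator
\[H_G=\sum_{e\in E}P_e\qquad\text{on}\qquad \mathcal H=\bigotimes_{v\in V}\mathcal H_v.\]
Its kernel is spanned by one unit vector $\Psi$, the \emph{ground state}. The central question is whether the rest of the spectrum stays away from zero as the graph grows.

Affleck, Kennedy, Lieb and Tasaki answered this for the chain, giving rigorous support to Haldane's prediction for integer spins, and conjectured a gap in two dimensions as well. Kennedy, Lieb and Tasaki \cite{KLT} proved uniqueness of the infinite-volume ground state on the hexagonal lattice, but the gap resisted proof for three decades. Abdul-Rahman, Lemm, Lucia, Nachtergaele and Young \cite{ALLNY} obtained it after inserting at least three extra vertices in every edge. For the hexagonal lattice itself, it was demonstrated by Pomata and Wei \cite{PW} and by Lemm, Sandvik and Wang \cite{LSW}. Both works verify a finite-size criterion, in the tradition of Knabe \cite{Knabe}, by large numerical calculations, and \cite{PW} also covers the other Archimedean lattices of degree three.

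Less is known for degree four. Guo, Pomata and Wei \cite{GPW} treated, again numerically, the kagome lattice with every edge subdivided once, as well as two specially constructed 4-regular lattices. They single out the kagome and square lattices as open cases. For general graphs, the strongest result that we know of is due to Lucia and Young \cite{LY}, and it requires every edge to be subdivided a number of times that is linear in the maximum degree.

\subsection{Our results}

The \emph{kagome lattice} $\Kag$ is the 4-regular tiling of the plane by triangles and hexagons in which every edge separates a triangle from a hexagon. For $L\geq3$, let $\Kag_L$ be the corresponding graph on the torus with $L\times L$ unit cells.

\begin{definition}
Let $\gap(G)$ be the smallest positive eigenvalue of $H_G$. The AKLT model is \emph{gapped} on a family of graphs if there is $\gamma>0$ such that $\gap(G)\geq\gamma$ for every $G$ in the family.
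\end{definition}

Our main theorem settles the kagome case.

\begin{theorem}\label{thm:kagome}
The AKLT model is gapped on the family $\{\Kag_L\}_{L\geq3}$.
\end{theorem}

The second theorem determines when a bound on the degree is enough by itself. It assumes no planarity, periodicity or subdivision, so it applies to expanders, for example.

\begin{theorem}\label{thm:cubic}
The AKLT model is gapped on the family of all graphs of maximum degree at most $\Delta$ if and only if $\Delta\leq3$.
\end{theorem}

The constants $\gamma$ that we obtain are extremely small and we do not evaluate them. Our arguments do not settle the square lattice.

\subsection{Application}

On an infinite graph, an observable is \emph{local} if it acts on finitely many vertices. A \emph{zero-energy state} is a state $\omega$ on the local observables with $\omega(P_e)=0$ for every edge $e$. Our proofs give the following infinite-volume statement, which extends the uniqueness theorem of \cite{KLT}.

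\begin{corollary}\label{cor:infinite}
Let $G$ be the kagome lattice, or an infinite connected graph of maximum degree at most three. Then $G$ has exactly one zero-energy state $\omega$. There is an absolute constant $\gamma>0$ such that every local observable $A$ satisfies
\[\sum_e\omega\big(A^*[P_e,A]\big)\geq\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).\]
\end{corollary}

\section{Proof Approach}\label{sec:approach}

Arovas, Auerbach and Haldane \cite{AAH} observed that the AKLT ground state is described by a classical system of unit vectors with edge weight $1-x\cdot y$. This is a continuous colourings model, since the weight vanishes exactly when the two spins agree. If the spins are restricted to the vertices of a regular tetrahedron, it becomes the model of proper 4-colourings.

A related model was studied by Galanis, Goldberg and Yang \cite{GGY}, who refined an argument of Jonasson \cite{Jonasson} to find the uniqueness threshold of the 3-state antiferromagnetic Potts model on the tree. (The threshold for any number of states has since been determined in \cite{WXY}.) They track ratios through a recursion that is linear-fractional in each input, and maximise over all inputs that obey the current bound. This leaves explicit inequalities to check. They gain the necessary accuracy by integrating out two levels of the tree together. Like them, we combine recursions for ratios with a priori bounds, here on graphs with cycles. On the kagome lattice we remove a whole triangle at each step, and in degree three the decisive bound comes from integrating out two vertices together.

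To get from classical correlation decay to the quantum gap, we use a short comparison inequality (Lemma~\ref{lem:compare}), followed by the spectral independence method of Anari, Liu and Oveis Gharan \cite{ALO}.

\subsection{The classical spin system}\label{sec:classical}

We recall the representation used in \cite{AAH,KLT}. Identify $\mathcal H_v$ with the homogeneous polynomials of degree $d_v$ in $z_v\in\mathbb C^2$, with the $L^2$ inner product of the unit sphere of $\mathbb C^2$. The Hopf map sends a unit vector $z_v$, taken up to phase, to a point $x_v$ of the unit sphere $\Sph\subset\mathbb R^3$, and
\[|\det(z_u,z_v)|^2=(1-x_u\cdot x_v)/2.\]
The ground state is proportional to $\prod_{uv\in E}\det(z_u,z_v)$ (see Lemma~\ref{lem:kernel}). Thus $|\Psi|^2$ is the density of the distribution
\[\mu(dx)\propto\prod_{uv\in E}(1-x_u\cdot x_v)\prod_{v\in V}dx_v\]
on $\Sph^V$. Throughout, integrals over $\Sph$ use the uniform probability measure.

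Given a finite set $B$ of \emph{free} vertices, a \emph{pinning} $\tau$ assigns spins to all other vertices. We write $\mu^\tau$ for the distribution that agrees with $\tau$ outside $B$ and has density on $B$ proportional to the product of the weights of the edges that meet $B$. This makes sense for every $\tau$, and on infinite graphs too. On a finite graph, it is a version of the conditional distribution of $\mu$.

Every $\psi\in\mathcal H$ gives a function $F=\psi/\Psi$. The phases cancel, so $F$ is a function on $\Sph^V$, defined almost everywhere. We have $\E_\mu|F|^2=\|\psi\|^2$ and $\E_\mu F=\langle\Psi,\psi\rangle$, and hence
\begin{equation}\label{eq:var}
\Var_\mu F=\|\psi\|^2-|\langle\Psi,\psi\rangle|^2.
\end{equation}
The next lemma, proved in Section~\ref{sec:compare}, bounds the local variances of $F$ by the local energy of $\psi$.

\newcommand{\statecompare}{Let $B\subseteq V$ be non-empty, let $H_B$ be the sum of $P_e$ over the edges that meet $B$, and let $\gamma_B$ be the smallest positive eigenvalue of $H_B$. For every $\psi\in\mathcal H$, the function $F=\psi/\Psi$ satisfies
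\[\E_\mu\Var(F\mid x_{V\setminus B})\leq\gamma_B^{-1}\langle\psi,H_B\psi\rangle.\]}
\begin{lemma}\label{lem:compare}\statecompare\end{lemma}

Classical dynamics have been used before to prove gaps for Hamiltonians that are built from those dynamics \cite{VWPC}. Lemma~\ref{lem:compare} needs no such relation.

\subsection{A condition for the gap}

It will help to pin vertices in small groups. A \emph{cell system} for $G$ is a family $(X_i)_{i\in I}$ of sets of at most six vertices, with union $V$, in which each cell is adjacent to at most six others. Here two cells are \emph{adjacent} if they intersect or are joined by an edge. For $S\subseteq I$, let
\[V(S)=V\setminus\bigcup_{i\notin S}X_i\]
be the set that remains free when the cells outside $S$ are pinned.

For $i,j\in S$, consider two pinnings $\tau,\tau'$ with free set $V(S\setminus\{j\})$ that agree outside $V(S)$, so that they differ only on $X_j$. Let $\delta_{ij}(S)$ be the supremum, over such pairs, of the total variation distance between the laws of $x_{X_i}$ under $\mu^\tau$ and $\mu^{\tau'}$.

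\begin{condition}\label{cond}
Let $\eta$ be a positive integer. A finite graph satisfies this condition for $\eta$ if it has a cell system such that $\sum_{j\in S}\delta_{ij}(S)\leq\eta$ for all $S\subseteq I$ and $i\in S$.
\end{condition}

\newcommand{\statecriterion}{For every $\eta$ there is $\gamma>0$ such that $\gap(G)\geq\gamma$ whenever $G$ has maximum degree at most four and satisfies Condition~\ref{cond} for $\eta$.}
\begin{proposition}\label{prop:criterion}\statecriterion\end{proposition}

We prove Proposition~\ref{prop:criterion} in Section~\ref{sec:conclude}.

\subsection{Verifying the condition}

On the kagome lattice, the cells are the hexagons. Two of them are adjacent exactly when they share a vertex, so they form a cell system. The following lemma is proved in Section~\ref{sec:kagome}.

\newcommand{\statekagome}{Let $G$ be $\Kag$ or $\Kag_L$. Let $S$ be a finite set of hexagons and let $Y$ be a non-empty finite union of hexagons. Suppose that two pinnings with free set $V(S)$ differ only at distance at least $d$ from $Y$. Then the resulting laws of $x_Y$ are within total variation distance $40|Y|(1.001)^{-d}$.}
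\begin{lemma}\label{lem:kagome}\statekagome\end{lemma}

In degree three, the cells are single vertices. Balls may now grow exponentially, so we must bound the sum of the influences as well as their decay. We do both in Section~\ref{sec:cubic}.

\newcommand{\statecubic}{Let $G$ have maximum degree at most three. If two pinnings with the same finite free set differ only at distance at least $d$ from a finite set $Y$, then the resulting laws of $x_Y$ are within total variation distance $26|Y|(25/26)^d$. Moreover, if $G$ is finite, then it satisfies Condition~\ref{cond} for $\eta=2500$.}
\begin{lemma}\label{lem:cubic}\statecubic\end{lemma}

The last ingredient, proved in Section~\ref{sec:four}, is the negative half of Theorem~\ref{thm:cubic}.

\begin{lemma}\label{lem:four}
The AKLT model is not gapped on the family of all graphs of maximum degree at most four.
\end{lemma}

\section{Concluding the gap}\label{sec:conclude}

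Here we derive the main results from Lemmas~\ref{lem:compare}, \ref{lem:kagome}, \ref{lem:cubic} and~\ref{lem:four}. The corollary also uses the description of the kernels in Lemma~\ref{lem:kernel}. The first two steps of the next proof are the local-to-global argument of \cite{AL,ALO}, and the use of a sparse random set in the third is due to Chen, Liu and Vigoda \cite{CLV}. We give the details because our spins are continuous and our cells overlap.

\begin{recriterion}\statecriterion\end{recriterion}
\begin{proof}
Fix $\psi\in\mathcal H$ and put $F=\psi/\Psi$. For $S\subseteq I$, let
\[D(S)=\E_\mu\Var(F\mid x_{V\setminus V(S)}),\]
so that $D(\emptyset)=0$ and $D(I)=\Var_\mu F$.

\medskip\noindent{\bf Step 1.} We show that
\begin{equation}\label{eq:down}
(|S|-\eta)D(S)\leq\sum_{i\in S}D(S\setminus\{i\}).
\end{equation}
Fix the spins outside $V(S)$ and work in the space of mean-zero $L^2$ functions for the conditional distribution. Let $E_i$ be conditional expectation given $x_{X_i}$. The operator $E_iE_jE_i$ is self-adjoint, and it multiplies the oscillation of a bounded real function of $x_{X_i}$ by at most $\delta_{ij}\delta_{ji}$. Applying this to its powers, and using the spectral theorem and the density of bounded functions, we get $\|E_iE_jE_i\|\leq\delta_{ij}\delta_{ji}$. Therefore $\|E_jE_i\|\leq\sqrt{\delta_{ij}\delta_{ji}}$.

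Let $f$ be $F$ minus its conditional mean, let $f_i=E_if$, and let $s=\sum_{i\in S}\|f_i\|^2$. Then
\[\Big\|\sum_if_i\Big\|^2\leq\sum_{i,j}\sqrt{\delta_{ij}\delta_{ji}}\,\|f_i\|\|f_j\|\leq\frac12\sum_{i,j}\big(\delta_{ij}\|f_i\|^2+\delta_{ji}\|f_j\|^2\big)\leq\eta s.\]
Since $s=\langle f,\sum_if_i\rangle$, it follows that $s\leq\eta\|f\|^2$. Now average over the fixed spins. The average of $\|f\|^2$ is $D(S)$ and, by the law of total variance, that of $\|f_i\|^2$ is $D(S)-D(S\setminus\{i\})$. This gives \eqref{eq:down}.

\medskip\noindent{\bf Step 2.} Let $C\subseteq I$, and let $a_k$ be the average of $D$ over the $k$-element subsets of $C$. By \eqref{eq:down}, $(k-\eta)a_k\leq ka_{k-1}$. So $a_k/\binom k\eta$ is non-increasing for $\eta\leq k\leq|C|$. Comparing $k=|C|$ with $k=\eta$ gives
\begin{equation}\label{eq:small}
D(C)\leq\sum_{B\subseteq C,\ |B|\leq\eta}D(B),
\end{equation}
which is also trivially true if $|C|<\eta$.

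Next, let $S$ contain each element of $I$ independently with probability $p=1/144$. If $|I|\geq\eta$, the same monotonicity for $C=I$ gives
\begin{equation}\label{eq:sparse}
\E D(S)\geq D(I)\,\E\binom{|S|}{\eta}\Big/\binom{|I|}{\eta}=p^\eta D(I).
\end{equation}
If $|I|<\eta$, the bound $\E D(S)\geq p^\eta D(I)$ follows by considering the event $S=I$.

\medskip\noindent{\bf Step 3.} Split $S$ into connected components $C$ under cell adjacency. The sets $V(C)$ partition $V(S)$ and no edge joins two of them, so their spins are conditionally independent. The Efron--Stein inequality gives $D(S)\leq\sum_CD(C)$. Hence, by \eqref{eq:sparse},
\[D(I)\leq p^{-\eta}\sum_{C\text{ connected}}p^{|C|}D(C).\]

If $|B|\leq\eta$, then at most $24\eta$ edges meet $V(B)$. All spins are at most $2$, so only finitely many operators $H_{V(B)}$ can arise, up to relabelling and tensoring with the identity. Let $\gamma_0=\gamma_0(\eta)>0$ be the least positive eigenvalue of any of them. Lemma~\ref{lem:compare} and \eqref{eq:small} give
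\[D(C)\leq2^{|C|}\gamma_0^{-1}\sum_{e\text{ meeting }V(C)}\langle\psi,P_e\psi\rangle.\]

Choose a cell containing each vertex. If $uv$ meets $V(C)$, then $C$ contains the chosen cell of $u$ or that of $v$. At most $36^k$ connected sets of size $k$ contain a given cell, since each is covered by a walk of length $2(k-1)$ from that cell. We conclude that
\[\Var_\mu F\leq2p^{-\eta}\gamma_0^{-1}\sum_{k\geq1}(72p)^k\,\langle\psi,H_G\psi\rangle=2p^{-\eta}\gamma_0^{-1}\langle\psi,H_G\psi\rangle.\]
By \eqref{eq:var}, we may take $\gamma=p^\eta\gamma_0/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:kagome} and~\ref{thm:cubic}]
On $\Kag_L$, Lemma~\ref{lem:kagome} gives $\delta_{ij}(S)\leq240(1.001)^{-d}$, where $d$ is the distance between $X_i$ and $X_j$. The number of hexagons within distance $d$ of $X_i$ is $O((d+1)^2)$, uniformly in $L$. So Condition~\ref{cond} holds for some $\eta$ independent of $L$, and Proposition~\ref{prop:criterion} gives Theorem~\ref{thm:kagome}. Theorem~\ref{thm:cubic} follows from the same proposition and Lemmas~\ref{lem:cubic} and~\ref{lem:four}.
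\end{proof}

For a finite set $Y$ and a continuous function $f$ on $\Sph^Y$, define the operator $A_f$ on $\bigotimes_{v\in Y}\mathcal H_v$ by $\langle\psi,A_f\psi\rangle=\int f|\psi|^2$. Every operator on this space has this form. Indeed, if $\tr(MA_f)=0$ for all $f$, then the polynomial kernel $M(z,\bar z')$ of $M$ vanishes when $z=z'$, which forces $M=0$.

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Let $\omega$ be a zero-energy state and let $A_f$ be a local observable on $Y$, where we may assume that $Y$ is a union of cells. Take a finite set $S$ of cells such that $V(S)$ contains every vertex within distance $d$ of $Y$.

The restriction of $\omega$ to $V(S)$ and its neighbours is a mixture of unit vectors $\psi\in\ker H_{V(S)}$. By Lemma~\ref{lem:kernel}, each $|\psi|^2$ is the product of the weights of the edges meeting $V(S)$ and a function of the spins outside $V(S)$. Hence $\omega(A_f)$ is an average of the numbers $\E_{\mu^\tau}f$. By Lemma~\ref{lem:kagome} or~\ref{lem:cubic}, the diameter of this set of numbers tends to zero as $d\to\infty$. So there is at most one zero-energy state.

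Now consider the ground states of $\Kag_L$ or, in degree three, of the subgraphs induced by growing balls. Every fixed local observable is defined on all sufficiently large members of the sequence. A subsequence of the ground states converges on local observables, and its limit is a zero-energy state. In finite volume,
\[\langle\Psi,A^*[H,A]\Psi\rangle=\langle A\Psi,HA\Psi\rangle\geq\gamma\big(\|A\Psi\|^2-|\langle\Psi,A\Psi\rangle|^2\big).\]
The observable $A^*[H,A]$ is local and eventually independent of the volume, so the inequality passes to the limit.
\end{proof}

\section{Proving the comparison inequality}\label{sec:compare}

The following fact is standard \cite{AAH,KLT}.

\begin{lemma}\label{lem:kernel}
A polynomial $\psi\in\mathcal H$ lies in $\ker H_B$ if and only if
\[\psi=\chi\prod_{uv\text{ meeting }B}\det(z_u,z_v)\]
for a polynomial $\chi$. In that case, $\chi$ does not depend on $z_v$ for any $v\in B$.
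\end{lemma}
\begin{proof}
Setting $z_u=z_v$ is an $SU(2)$-equivariant map from $\mathcal H_u\otimes\mathcal H_v$ onto the homogeneous polynomials of degree $d_u+d_v$. Its kernel is therefore $\ker P_{uv}$, and has dimension $(d_u+1)(d_v+1)-(d_u+d_v+1)=d_ud_v$. The multiples of $\det(z_u,z_v)$ lie in this kernel and form a space of the same dimension. The determinants of different edges are irreducible and not proportional, so unique factorisation gives the first claim. For $v\in B$, the product already has degree $d_v$ in $z_v$, which gives the second.
\end{proof}

\begin{recompare}\statecompare\end{recompare}
\begin{proof}
Let $\psi'$ be the orthogonal projection of $\psi$ onto $\ker H_B$. By Lemma~\ref{lem:kernel}, the function $F'=\psi'/\Psi$ depends only on $x_{V\setminus B}$. Conditional expectation is the best $L^2$ approximation by such a function, so
\[\E_\mu\Var(F\mid x_{V\setminus B})\leq\E_\mu|F-F'|^2=\|\psi-\psi'\|^2\leq\gamma_B^{-1}\langle\psi,H_B\psi\rangle.\qedhere\]
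\end{proof}

\section{Bounds from the triangle recursion --- Proof of Lemma~\ref{lem:kagome}}\label{sec:kagome}

Two vertices of a triangle are joined by a path of length one and a path of length two, which contribute to their correlation with opposite signs. We retain this cancellation by treating the triangle as a single factor.

\subsection{The weight of a triangle}

Identify $\mathbb R^8$ with the space of pairs $(a,A)$, where $a\in\mathbb R^3$ and $A$ is a traceless symmetric $3\times3$ matrix. We use $|\cdot|$ for the Euclidean norm of a real or complex tensor; for matrices, this is the Frobenius norm. Put
\[\phi(x)=\Big(\sqrt3\,x,\ \sqrt{15/2}\,\big(xx^{\mathsf T}-\tfrac13\mathrm{Id}\big)\Big).\]
Since $\int(a\cdot x)^2dx=|a|^2/3$ and $\int(x^{\mathsf T}Ax)^2dx=2|A|^2/15$, the coordinates of $\phi$ have mean zero and are orthonormal.

Let $w(x,y,z)=\frac98(1-x\cdot y)(1-y\cdot z)(1-z\cdot x)$. Writing $\hat x=xx^{\mathsf T}-\frac13\mathrm{Id}$, we have
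\[(x\cdot y)(x\cdot z)=y^{\mathsf T}\hat xz+\tfrac13y\cdot z,\qquad (x\cdot y)(y\cdot z)(z\cdot x)=\tr(\hat x\hat y\hat z)+\tfrac13\tr(\hat x\hat y+\hat y\hat z+\hat z\hat x)+\tfrac19.\]
Expanding the product therefore gives
\begin{equation}\label{eq:expand}
w=1+K(\phi(x),\phi(y))+K(\phi(y),\phi(z))+K(\phi(z),\phi(x))+M(\phi(x),\phi(y),\phi(z)),
\end{equation}
where $K$ and $M$ are the symmetric tensors
\begin{align*}
K\big((a,A),(b,B)\big)&=-\tfrac14a\cdot b-\tfrac1{20}\tr(AB),\\
M\big((a,A),(b,B),(c,C)\big)&=\sqrt{\tfrac3{160}}\,\big(b^{\mathsf T}Ac+c^{\mathsf T}Ba+a^{\mathsf T}Cb\big)-\sqrt{\tfrac3{1000}}\,\tr(ABC).
\end{align*}

\begin{lemma}\label{lem:norms}
Let $\beta=2/\sqrt5$.
\begin{enumerate}
\item\label{it:K} $K$ has operator norm $1/4$, and $|K|^2=1/5$.
\item\label{it:M} $|M|^2=29/100$. For every $p\in\mathbb C^8$, the tensor $M(p,\cdot,\cdot)$ is orthogonal to $K$ and satisfies $|M(p,\cdot,\cdot)|\leq|p|/4$.
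\item\label{it:inj} For $q,q'\in\mathbb R^8$, we have $|M(\cdot,q,q')|\leq|q||q'|/\sqrt{40}$.
\item\label{it:bdry} For $n,n'\in\Sph$, there is $q\in\mathbb R^8$ with $|q|\leq\beta$ such that
\[(1-n\cdot x)(1-n'\cdot x)=(1+n\cdot n'/3)\,(1+q\cdot\phi(x)).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Item~\ref{it:K} holds because $K$ is diagonal and $3/16+5/400=1/5$.

For Item~\ref{it:M}, it suffices to consider real $p=(a,A)$. Let $B$ and $C$ range over an orthonormal basis of the traceless symmetric matrices. From
\[\sum_BB_{ij}B_{kl}=\tfrac12(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})-\tfrac13\delta_{ij}\delta_{kl},\]
where $\delta$ is the Kronecker symbol, we get $\sum_BB^2=\frac53\mathrm{Id}$ and $\sum_BBAB=A/6$. Hence
\[\sum_{B,C}\tr(ABC)^2=\sum_B\Big(\tfrac12\tr(A^2B^2)+\tfrac12\tr(ABAB)-\tfrac13\tr(AB)^2\Big)=\tfrac7{12}|A|^2.\]
The four terms of $M(p,\cdot,\cdot)$ lie in mutually orthogonal blocks, so
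\[|M(p,\cdot,\cdot)|^2=2\cdot\tfrac3{160}\cdot\tfrac53|a|^2+\big(\tfrac3{160}+\tfrac3{1000}\cdot\tfrac7{12}\big)|A|^2=\tfrac1{16}|a|^2+\tfrac{41}{2000}|A|^2.\]
This gives the bound $|p|/4$, and also $|M|^2=3/16+41/400=29/100$. The inner product of $K$ with $M(p,\cdot,\cdot)$ is a rotation-invariant linear function of $(a,A)$, and so it is zero.

For Item~\ref{it:inj}, write $q=(b,B)$ and $q'=(c,C)$. A traceless symmetric $3\times3$ matrix $A$ has operator norm at most $\sqrt{2/3}\,|A|$. Consequently,
\[|M(p,q,q')|\leq\frac{|a|\big(|B||c|+|b||C|\big)+|A|\big(|b||c|+|B||C|\big)}{\sqrt{80}}\leq\frac{(|a|+|A|)|q||q'|}{\sqrt{80}}\leq\frac{|p||q||q'|}{\sqrt{40}}.\]

For Item~\ref{it:bdry}, put $s=n\cdot n'$. The left-hand side is $1+s/3-(n+n')\cdot x+n^{\mathsf T}\hat xn'$. Its last two terms are orthogonal and have squared $L^2$ norms $(2+2s)/3$ and $(3+s^2)/45$. Thus
\[|q|^2=\frac{33+30s+s^2}{5(3+s)^2}=\frac45-\frac{3(1-s)^2}{5(3+s)^2}\leq\beta^2.\qedhere\]
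\end{proof}

\subsection{The ratios and their recursion}

Let $U$ be a finite set of triangles of $\Kag$, or a proper subset of the triangles of $\Kag_L$. Call a vertex \emph{inner} if it lies in two triangles of $U$, and \emph{outer} if it lies in exactly one. If $U$ is non-empty, it has an outer vertex. A \emph{weighting} assigns to each outer vertex $v$ a vector $q_v\in\mathbb R^8$ with $|q_v|\leq\beta$. A set $R$ is \emph{open} if it consists of outer vertices with $q_v=0$.

For an open set $R$ and a complex parameter $\kappa$, define
\[Z_R(U)=\int\bigotimes_{v\in R}\phi(x_v)\ \prod_{t\in U}\big(1+\kappa(w_t-1)\big)\prod_{v\text{ outer}}\big(1+q_v\cdot\phi(x_v)\big)\,dx,\qquad T_R(U)=\frac{Z_R(U)}{Z_\emptyset(U)}.\]
Here $w_t$ is $w$ evaluated at the spins of $t$, and the integral is over the inner and outer vertices. The tensors $T_R$ are the ratios that we track. The value of interest is $\kappa=1$.

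Fix $t\in U$ and let $U'=U\setminus\{t\}$. The inner vertices of $t$ become outer in $U'$, and we give them the weight $0$. Suppose that $Z_\emptyset(U')\neq0$. For each set $\sigma$ with $R\cap t\subseteq\sigma\subseteq t$ and $|\sigma|\geq2$, let $\sigma^\circ$ be its set of inner vertices, and form a tensor as follows.
\begin{itemize}
\item Start from $K$ if $|\sigma|=2$, and from $M$ if $|\sigma|=3$, with indices labelled by $\sigma$.
\item Contract the index of each outer vertex $v\in\sigma\setminus R$ with $q_v$.
\item Multiply by $T_{(R\setminus t)\cup\sigma^\circ}(U')$, contracting the indices in $\sigma^\circ$.
\end{itemize}
The remaining indices are labelled by $R$. Let $N_R$ be the sum of these tensors over $\sigma$. Substituting \eqref{eq:expand} for $w_t$ and integrating over the outer vertices of $t$, we obtain
\begin{equation}\label{eq:Zrec}
Z_\emptyset(U)=(1+\kappa N_\emptyset)Z_\emptyset(U'),
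\end{equation}
and $Z_R(U)=\kappa N_RZ_\emptyset(U')$ whenever $R$ meets $t$. In the latter case, terms with $\sigma\not\supseteq R\cap t$ disappear because $\int\phi=0$. Hence, provided that $Z_\emptyset(U)\neq0$,
\begin{equation}\label{eq:Trec}
T_R(U)=\frac{\kappa N_R}{1+\kappa N_\emptyset}\qquad\text{if }R\cap t\neq\emptyset.
\end{equation}

We now exhibit bounds that this recursion preserves. Proving non-vanishing together with bounds on ratios is a device from the theory of polymer models \cite{GK}.

\begin{lemma}\label{lem:invariant}
Let $\kappa_0=1.001$, $\alpha_0=1$, $\alpha_1=3/4$, and $\alpha_k=11/20$ for $k\geq2$. For every $U$, every weighting and all $|\kappa|\leq\kappa_0$, we have $Z_\emptyset(U)\neq0$, and $|T_R(U)|\leq\alpha_{|R|}$ for every open set $R$.
\end{lemma}
\begin{proof}
We use induction on $|U|$; the empty set is trivial. We repeatedly use Lemma~\ref{lem:norms} and the fact that applying a linear map to some indices of a tensor multiplies its norm by at most the operator norm of the map. In particular, Item~\ref{it:M} says that $M$ has operator norm at most $1/4$ as a map from one index to two, and hence also from two indices to one.

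First choose $t$ with an outer vertex. A term of $N_\emptyset$ with $|\sigma|=2$ is bounded by $\alpha_2/\sqrt5$, $\beta\alpha_1/4$ or $\beta^2/4$, according to whether $\sigma$ has two, one or no inner vertices. All three numbers are below $1/4$. The term with $\sigma=t$ is bounded by $(\beta/4)\max\{\alpha_2,\beta\alpha_1,\beta^2\}<1/5$. So $|N_\emptyset|<0.95$, and \eqref{eq:Zrec} gives $Z_\emptyset(U)\neq0$.

Now let $|R|=k\geq1$, and apply \eqref{eq:Trec} with a triangle $t$ that meets $R$. The terms of $N_\emptyset$ in which $\sigma$ meets $R$ vanish, since the weights on $R$ are zero.

\medskip\noindent{\bf Case 1: $|R\cap t|=3$.} Here $N_\emptyset=0$ and $|N_R|\leq|M|\alpha_{k-3}<0.54$, so $|T_R|<\alpha_k$.

\medskip\noindent{\bf Case 2: $|R\cap t|=2$.} Again $N_\emptyset=0$. One term of $N_R$ is $K\otimes T_{R\setminus t}(U')$. The other is $M$ applied to one index of a tensor whose norm is at most $\max\{\alpha_{k-1},\beta\alpha_{k-2}\}\leq\beta$. The two terms are orthogonal by Item~\ref{it:M}. Therefore $|N_R|^2\leq1/5+\beta^2/16=1/4$, and $|T_R|<\alpha_k$.

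\medskip\noindent{\bf Case 3: $|R\cap t|=1$.} It suffices to show that
\[\xi:=|N_R|/\alpha_k+|N_\emptyset|\leq1/\kappa_0.\]
Note that $\alpha_{k+1}\leq\alpha_k$ and $\alpha_{k-1}\leq\frac{15}{11}\alpha_k$. If the other two vertices of $t$ are both inner, then
\[\xi\leq\frac12+\frac{\alpha_{k+1}}{4\alpha_k}+\frac{\alpha_2}{\sqrt5}<0.996.\]
If one is inner and one is outer, then
\[\xi\leq\frac14+\frac{\beta\alpha_{k-1}}{4\alpha_k}+\frac\beta4+\frac{\beta\alpha_1}4<0.947.\]
If both are outer, then Item~\ref{it:inj} gives
\[\xi\leq\Big(\frac\beta2+\frac{\beta^2}{\sqrt{40}}\Big)\frac{\alpha_{k-1}}{\alpha_k}+\frac{\beta^2}4<0.983.\]
In each display, the last summand bounds $|N_\emptyset|$. Since $1/\kappa_0>0.999$, the induction is complete.
\end{proof}

\subsection{Decay of the influence of the boundary}

The bounds hold on a disc of radius greater than one, and this yields exponential decay. Arguments of this kind appear in \cite{Gamarnik,Regts}.

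\begin{lemma}\label{lem:schwarz}
Suppose that two weightings of $U$ vanish at an outer vertex $v$ and differ only at distance at least $d\geq1$ from $v$. Then their ratios at $\kappa=1$ satisfy $|T_{\{v\}}-\tilde T_{\{v\}}|\leq\frac32\kappa_0^{1-d}$.
\end{lemma}
\begin{proof}
We claim that if $R$ is open for both weightings, and they differ only at distance at least $d$ from $R$, then $T_R-\tilde T_R$ vanishes to order at least $d-1$ at $\kappa=0$. This is trivial if $d\leq1$ or $R=\emptyset$. Otherwise, use induction on $|U|$ and take a triangle $t$ meeting $R$. The weightings agree on $t$, and every open set occurring in $N_R$ or $N_\emptyset$ lies within distance one of $R$. So $N_R-\tilde N_R$ and $N_\emptyset-\tilde N_\emptyset$ vanish to order at least $d-2$. The factors $\kappa$ in \eqref{eq:Trec} give the claim.

By Lemma~\ref{lem:invariant}, $T_{\{v\}}-\tilde T_{\{v\}}$ is analytic and has norm at most $3/2$ for $|\kappa|\leq\kappa_0$. Divide it by $\kappa^{d-1}$ and apply the maximum principle.
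\end{proof}

\begin{rekagome}\statekagome\end{rekagome}
\begin{proof}
We may assume that $d\geq3$, since otherwise the bound exceeds one. Call the pinnings $\tau$ and $\tau'$. Pin also the vertices of $Y\cap V(S)$, to values $y$. Let $Z(y,\tau)$ be the integral, over the remaining free spins, of the product of the weights of the edges that meet them.

The pinned set is now a non-empty union of hexagons. A triangle that meets a hexagon shares an edge with it, so no triangle has exactly one pinned vertex. Let $U$ be the set of triangles with no pinned vertex. An outer vertex of $U$ has two pinned neighbours, which define its weight by Item~\ref{it:bdry} of Lemma~\ref{lem:norms}. A free vertex in no triangle of $U$ has four pinned neighbours and can be integrated separately. Thus $Z(y,\tau)$ equals $Z_\emptyset(U)$ at $\kappa=1$, times positive factors each depending only on the neighbours of a single vertex. As $d\geq3$, these factors cancel from
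\[\Gamma=\log\frac{Z(y',\tau)}{Z(y,\tau)}-\log\frac{Z(y',\tau')}{Z(y,\tau')}.\]

Replacing $y$ by $y'$ changes the weights of at most $4|Y|$ outer vertices, all adjacent to $Y$. Make these changes one at a time. Changing the weight of $v$ from $q$ to $q'$ multiplies $Z_\emptyset(U)$ by
\[\frac{1+q'\cdot T_{\{v\}}}{1+q\cdot T_{\{v\}}},\]
where $T_{\{v\}}$ is computed with weight zero at $v$. The vector $T_{\{v\}}$ is real and has norm at most $3/4$. On this ball, the logarithm of the displayed factor is Lipschitz with constant $2\beta/(1-3\beta/4)<6$. Replacing $\tau$ by $\tau'$ alters weights only at distance at least $d-2$ from $v$. So Lemma~\ref{lem:schwarz} gives
\[|\Gamma|\leq4|Y|\cdot6\cdot\tfrac32\kappa_0^{3-d}\leq40|Y|\kappa_0^{-d}=:\varepsilon.\]

The density of $y$ under $\mu^\tau$ is proportional to $Z(y,\tau)$ times a product of edge weights that is the same for $\tau$ and $\tau'$. The two normalised densities are therefore within a factor $e^\varepsilon$ of each other. Their total variation distance is at most $1-e^{-\varepsilon}\leq\varepsilon$.
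\end{proof}

\section{Analysing the recursion in degree three --- Proof of Lemma~\ref{lem:cubic}}\label{sec:cubic}

In this section, pinned spins may take any value in the closed unit ball. A neighbour pinned to $0$ has no effect, so we can add such neighbours when convenient.

A \emph{query} $Q=(G,B,u,v)$ consists of a graph of maximum degree at most three, a finite free set $B$, and two vertices $u,v$, each of which is pinned or has degree at most two. Given a pinning $\tau$, its value is
\[g_G(u,v)=\E_{\mu^\tau}[x_u\cdot x_v].\]
Thus $1-g_G(u,v)$ is the ratio by which the partition function changes when an edge $uv$ is added. The query is \emph{trivial} if $u=v$ or both vertices are pinned. Put $\theta=25/26$.

\subsection{Bounding the values}

\begin{lemma}\label{lem:apriori}
Every non-trivial query has $|g|\leq1/2$. If both of its vertices are free, then $|g|\leq2/5$.
\end{lemma}
\begin{proof}
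Suppose that $u$ is free, and condition on all other spins. Let $n,n'$ be the spins of its two neighbours, and let $s=n\cdot n'$. Then
\begin{equation}\label{eq:onevertex}
\int(1-n\cdot x)(1-n'\cdot x)\,dx=1+\frac s3,\qquad\int x\,(1-n\cdot x)(1-n'\cdot x)\,dx=-\frac{n+n'}3.
\end{equation}
So the conditional mean of $x_u$ is $m=-(n+n')/(3+s)$, and $|m|^2\leq(2+2s)/(3+s)^2\leq1/4$. This proves the first bound.

If $u$ and $v$ are both free, condition on all spins except these two. If they are not adjacent, the conditional value is the inner product of two such means, and has absolute value at most $1/4$. If they are adjacent, each has one other neighbour. Let $s$ be the inner product of the spins of these neighbours. The conditional value is then
\[\frac{-1/3+s/9}{1-s/9}.\]
This is linear-fractional in $s\in[-1,1]$, so it lies between its endpoint values $-2/5$ and $-1/4$.
\end{proof}

\subsection{Contraction of the recursion}

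Consider a non-trivial query with $u$ free, and let $u_1,u_2$ be the neighbours of $u$. In $G-u$, consider the queries with values $g_1=g_{G-u}(u_1,v)$, $g_2=g_{G-u}(u_2,v)$ and $g_3=g_{G-u}(u_1,u_2)$. Integrating out $x_u$ by \eqref{eq:onevertex} gives
\begin{equation}\label{eq:grec}
g_G(u,v)=-\frac{g_1+g_2}{3+g_3}.
\end{equation}
This identity is exact on graphs with cycles, and it remains valid if $v\in\{u_1,u_2\}$.

\begin{lemma}\label{lem:contract}
Suppose that two pinnings agree on the pinned vertices among $v,u_1,u_2$. There are at most three queries $Q_j$ with free set $B\setminus\{u\}$, and coefficients $\lambda_j\geq0$ with $\sum_j\lambda_j\leq\theta$, such that the values under the two pinnings satisfy
\[|g-\tilde g|\leq\sum_j\lambda_j|g(Q_j)-\tilde g(Q_j)|.\]
The two vertices of each $Q_j$ are taken from $v,u_1,u_2$ and a new isolated vertex with the same pinned value in both pinnings. Their choice, and the coefficients, depend only on which of $v,u_1,u_2$ are free.
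\end{lemma}
\begin{proof}
By \eqref{eq:grec},
\[|g-\tilde g|\leq\frac{|g_1-\tilde g_1|+|g_2-\tilde g_2|+|\tilde g|\,|g_3-\tilde g_3|}{3+g_3}.\]
We bound $|\tilde g|$ and $|g_3|$ by Lemma~\ref{lem:apriori}.
\begin{itemize}
\item If $u_1$ and $u_2$ are free, the coefficients sum to $(2+\frac12)/(3-\frac25)=25/26$.
\item If exactly one of them is free and $v$ is free, they sum to $(2+\frac25)/(3-\frac12)=24/25$.
\item If exactly one of them is free and $v$ is pinned, one of the first two differences is zero. The other coefficients sum to $(1+\frac12)/(3-\frac12)=3/5$.
\end{itemize}
Finally, if $u_1$ and $u_2$ are pinned, then $x_u$ is independent of the other spins. Its mean $m$ is the same for both pinnings, and $|m|\leq1/2$. So $g=\frac12g_{G-u}(u^*,v)$, where $u^*$ is a new isolated vertex pinned to $2m$.
\end{proof}

For a query $Q$ and a free vertex $z$, let $J_z(Q)$ be the largest change in its value that can be produced by pinning $z$ to two different unit vectors, maximised over all pinnings outside $B$.

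\begin{corollary}\label{cor:query}
Let $r\geq0$. If two pinnings differ only at distance greater than $r$ from $\{u,v\}$, then $|g-\tilde g|\leq2\theta^r$. Moreover, every query satisfies $\sum_{z\in B}J_z(Q)\leq208$.
\end{corollary}
\begin{proof}
Both claims are immediate for trivial queries. The first is clear for $r=0$, and follows for larger $r$ by induction from Lemma~\ref{lem:contract}.

For the second, use induction on $|B|$. The vertices $u,v,u_1,u_2$ contribute at most $2$ each. For any other $z$, apply Lemma~\ref{lem:contract} with $z$ pinned. This gives $J_z(Q)\leq\sum_j\lambda_jJ_z(Q_j)$, with the same $\lambda_j$ and $Q_j$ for all such $z$. The total is therefore at most $8+208\theta=208$.
\end{proof}

\subsection{From queries to marginals}

We recover the marginal at a vertex by inserting its edges one at a time, as in Weitz's telescoping argument \cite{Weitz}.

\begin{recubic}\statecubic\end{recubic}
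\begin{proof}
Let $u$ be a free vertex with free neighbours $u_1,\ldots,u_k$, where $k\leq3$. Let $G_i$ be $G$ with the edges $uu_i,\ldots,uu_k$ deleted, and let $h_i(x)=g_{G_i}(u,u_i)$ with $u$ pinned to $x$. This is the value of a query, since $u_i$ has degree at most two in $G_i$. The density of $x_u$ under $\mu^\tau$ is proportional to
\[\prod_{\text{pinned }v\sim u}(1-x\cdot\tau_v)\ \prod_{i=1}^k\big(1-h_i(x)\big).\]
By Lemma~\ref{lem:apriori}, $1-h_i\geq1/2$. Take two pinnings that agree on the pinned neighbours of $u$, and put $\varepsilon=\sum_i\sup_x|h_i(x)-\tilde h_i(x)|$. The unnormalised densities are within a factor $e^{2\varepsilon}$, so the normalised ones are within a factor $e^{4\varepsilon}$. Their total variation distance is at most $4\varepsilon$.

If the pinnings differ only at distance at least $d\geq2$ from $u$, Corollary~\ref{cor:query} bounds this distance by $24\theta^{d-2}\leq26\theta^d$. For $d\leq1$, the bound $26\theta^d$ is trivial. Coupling the free vertices of $Y$ one after another, and pinning each to its common value, proves the first claim.

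For Condition~\ref{cond}, take the cells to be single vertices. In $\sum_z\delta_{uz}(S)$, the vertex $u$ and its neighbours contribute at most $4$. By Corollary~\ref{cor:query}, the others contribute at most $4\cdot3\cdot208=2496$.
\end{proof}

\section{Graphs of degree four --- Proof of Lemma~\ref{lem:four}}\label{sec:four}

We use the detectability lemma in the form proved by Anshu, Arad and Vidick \cite{AAV}. Suppose that a sum of projections $P_e$ has kernel spanned by $\Psi$ and gap at least $\gamma$, and that each projection commutes with all but at most $k$ others. Then the product of the operators $1-P_e$, in any order, has norm at most $(1+\gamma/k^2)^{-1/2}$ on $\Psi^\perp$.

\begin{proof}[Proof of Lemma~\ref{lem:four}]
Suppose that $\gap(G)\geq\gamma>0$ for all graphs of maximum degree at most four. We first recall how this forces correlations to decay.

Let $A_v$ be the operator $A_f$ of Section~\ref{sec:conclude}, where $f$ is a coordinate of $x_v$. It is Hermitian, has norm at most one, and satisfies $A_v\Psi\perp\Psi$. The ground-state expectation of a product of such operators at distinct vertices is the $\mu$-expectation of the product of the coordinates. Properly colour the edges with seven colours, and let $\Pi$ be the product of the operators $1-P_e$, grouped by colour. If $O$ has norm at most one and acts at distance greater than $7m$ from $v$, then
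\begin{equation}\label{eq:cluster}
|\langle\Psi,OA_v\Psi\rangle|=|\langle\Psi,O\,\Pi^mA_v\Psi\rangle|\leq(1+\gamma/36)^{-m/2}.
\end{equation}
For the equality, absorb into the right-hand $\Psi$ every factor that can be commuted to it. The remaining factors act within distance $7m$ of $v$, so they commute with $O$ and are absorbed on the left.

Now fix $r$, and let $G$ run through 4-regular bipartite graphs with girth tending to infinity. Let $\pi$ be a path of length $\ell\leq r$ from $u$ to $v$. The neighbours of $\pi$ are distinct, and their pairwise distances in $G-\pi$ tend to infinity. Expand the weights of the edges leaving $\pi$, and integrate over $G-\pi$ first. By \eqref{eq:cluster} for $G-\pi$, every non-constant term has expectation tending to zero. What remains is the model on the path alone, so
\[\E_\mu[x_u\cdot x_v]=(-1/3)^\ell+o(1),\]
uniformly in $\pi$.

Let $\epsilon_v=\pm1$ according to the side of the bipartition. Substituting $\epsilon_vx_v$ for $x_v$ turns every edge weight into $1+x_u\cdot x_v$. Every monomial has a non-negative integral over $\Sph$, so $\epsilon_u\epsilon_v\E_\mu[x_u\cdot x_v]\geq0$ for all $u,v$. Put $\psi=\sum_v\epsilon_vA_v\Psi$, using the first coordinate at each vertex. Then $\psi\perp\Psi$ and, by rotation invariance,
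\[\|\psi\|^2\geq\frac{|V|}3\sum_{\ell=1}^r4\cdot3^{\ell-1}\big(3^{-\ell}-o(1)\big)=|V|\Big(\frac{4r}9-o(1)\Big).\]
On the other hand, $P_{uv}\psi=P_{uv}(\epsilon_uA_u+\epsilon_vA_v)\Psi$, so $\langle\psi,H_G\psi\rangle\leq4|E|=8|V|$. Hence $\gamma\leq18/r$. Since $r$ is arbitrary, this is a contradiction.
\end{proof}

\end{document}
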